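\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathrm{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_2}
\def\TC{\mathrm{TC}}
\def\Emb{\mathrm{Emb}}
\def\Imm{\mathrm{Imm}}
\def\tr{\mathrm{tr}}

\title{Periodicity and jumps in the immersion and embedding dimensions of real projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for each $q$ and all large $m$, the existence of an immersion or an embedding of the real projective space $\P^m$ in $\R^{2m-q}$ depends only on the last $11q+20$ binary digits of $m$ and on the number of ones in its binary expansion. One additional one turns an immersion into an embedding. We then determine exactly the sets of dimensions on which $2m-\Imm(\P^m)$ or $2m-\Emb(\P^m)$ is bounded. The answer is the same for both, and is given by the function in Landweber's theorem on equivariant maps of spheres. As an application, we compare the topological complexity of $\P^m$ with its symmetric version.
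\end{abstract}

\section{Introduction and description of main results}

Throughout, $\alpha(m)$ is the number of ones in the binary expansion of $m$, and $\nu(m)$ is the exponent of $2$ in $m$. Immersions and embeddings are smooth. We write $\Imm(\P^m)$ and $\Emb(\P^m)$ for the least dimension of a Euclidean space in which the real projective space $\P^m$ immerses, respectively embeds. It is convenient to work with the \emph{deficiencies}
$$\delta_I(m)=2m-\Imm(\P^m),\qquad \delta_E(m)=2m-\Emb(\P^m).$$
By Whitney's theorem, $0\le\delta_E(m)\le\delta_I(m)$.

\medskip
We study how these two numbers depend on $m$. The main results are Theorems~\ref{periodicity}, \ref{jumps} and~\ref{bounded}. The first one is a periodicity theorem.

\begin{theorem}\label{periodicity}
Let $q\ge1$ and $K=11q+20$. Suppose that $m,m'\ge2^K$, that $m\equiv m'\bmod 2^K$, and that $\alpha(m')\ge\alpha(m)$.
\begin{enumerate}
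\item If $\P^m$ immerses in $\R^{2m-q}$, then $\P^{m'}$ immerses in $\R^{2m'-q}$.
\item If $\P^m$ embeds in $\R^{2m-q}$, then $\P^{m'}$ embeds in $\R^{2m'-q}$.
\item If $\P^m$ immerses in $\R^{2m-q}$ and $\alpha(m')>\alpha(m)$, then $\P^{m'}$ embeds in $\R^{2m'-q}$.
\end{enumerate}
Further, every $\P^m$ with $\alpha(m)\ge9q+16$ embeds in $\R^{2m-q}$.
\end{theorem}

Thus each residue class modulo $2^K$ has two thresholds, which differ by at most $1$. For $m\ge2^K$ in the class, $\P^m$ immerses in $\R^{2m-q}$ exactly when $\alpha(m)$ reaches the first threshold, and embeds there exactly when $\alpha(m)$ reaches the second. Moving the upper ones of $m$ down to the positions $K,K+1,\ldots$ gives:

\begin{corollary}\label{finite}
For each $q$, the set of $m$ for which $\P^m$ immerses in $\R^{2m-q}$ is recognized by a finite automaton reading the binary digits of $m$, and is determined by the cases $m<2^{20q+36}$. The same holds for embeddings.\hfill$\square$
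\end{corollary}

The known results on this problem are collected in Davis' table~\cite{table}. Most of them have a hypothesis on $\alpha(m)$ and a congruence on $m$; see for instance \cite{BDM,Davis11,DZ,KW,Randall}. Each of those comes from a calculation, with a Postnikov tower or with a particular cohomology theory, and usually gives only one side of the answer. Theorem~\ref{periodicity} says that the \emph{complete} answer has this form in every deficiency. We know of no earlier result of this kind for general $q$.

\medskip
The deficiencies are far from being controlled by $\alpha(m)$ alone. To describe their behavior, write $k=8j+\varepsilon\ge1$ with $0\le\varepsilon\le7$, and set
\begin{equation}\label{mu}
\mu(k)=\begin{cases}4j+1,&\varepsilon=0;\\ 4j+\varepsilon,&1\le\varepsilon\le4;\\ 4j+4,&5\le\varepsilon\le7.\end{cases}
\end{equation}
This function is nondecreasing, and $\mu(k)\ge k/2$. It comes from Landweber's solution of a conjecture of Bredon (Theorem~\ref{landweber} below).

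\begin{theorem}\label{jumps}
Let $m=N+r$ with $N>0$ and $r\ge0$.
\begin{enumerate}
\item If $\alpha(N)>\mu(r+1)$ and $r<2^{\nu(N)}$, then $\P^m$ embeds in $\R^{2m-q}$ whenever $q\ge1$ and $11q+20\le\nu(N)$.
\item There is a number $q(r)$, depending only on $r$, such that $\P^m$ does not immerse in $\R^{2m-q(r)}$ if $\alpha(N)\le\mu(r+1)$.
\end{enumerate}
\end{theorem}

So, if $\alpha(N)$ and $r$ are fixed and $\nu(N)$ grows, both deficiencies of $\P^{N+r}$ tend to infinity for $r$ below a critical value $r_0$, and both stay bounded from $r_0$ on. Table~\ref{critical} lists the first values of $r_0$. For $\alpha(N)\ge2$, the difference $2\alpha(N)-r_0$ is $5,3,3,4$ according as $\alpha(N)\equiv0,1,2,3\bmod4$. By the calculation of Mahowald and Ravenel~\cite{MR}, $r_0$ is the stem of the root invariant of $2^{\alpha(N)-1}$.

\begin{table}[h]
\centerline{
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
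\hline
$\alpha(N)$&1&2&3&4&5&6&7&8&9\\ \hline
$r_0$&0&1&2&3&7&9&10&11&15\\ \hline
$2\alpha(N)-2$&0&2&4&6&8&10&12&14&16\\ \hline
\end{tabular}}
\caption{The critical value of $r$, and the first value covered by~(\ref{davis})\label{critical}}
\end{table}

The closest earlier work on the nonimmersion side is Davis' theorem~\cite{Davis84}, which states that, for even $N>0$,
\begin{equation}\label{davis}
\P^{N+2\alpha(N)-2}\ \mbox{ does not immerse in }\ \R^{2N-2\alpha(N)}.
\end{equation}
This bounds the deficiency for $r\ge2\alpha(N)-2$. For $r_0\le r<2\alpha(N)-2$, Theorem~\ref{jumps} improves by arbitrarily large amounts on what~(\ref{davis}) gives. Using $\mathit{tmf}$, Davis~\cite{Davis11} later reached $r=r_0$, with explicit bounds, for families with $\alpha(N)\equiv2\bmod4$. Part~1 of the theorem shows that $r_0$ can never be lowered.

On the positive side, the general constructions of Milgram~\cite{Milgram} and Steer~\cite{Steer} save $\alpha(m)+O(1)$ dimensions, and the later ones known to us (see~\cite{DDGM,table}) save a bounded amount when $\alpha(m)$ is bounded. In contrast, for $k>l$ Theorem~\ref{jumps} gives
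$$\Emb(\P^{2^k+2^l})\le 2(2^k+2^l)-\left\lfloor\frac{l-20}{11}\right\rfloor .$$

The two parts of Theorem~\ref{jumps} combine into a statement about all $m$. Let $\lambda(m)$ be the least $r\ge0$ for which $\alpha(m-r)\le\mu(r+1)$.

\begin{theorem}\label{bounded}
There is a function $F$ such that, for every $m\ge1$,
$$\frac{\lambda(m)}{40}-3\;\le\;\delta_E(m)\;\le\;\delta_I(m)\;\le\;F(\lambda(m)).$$
Thus, on any set of positive integers, $\delta_E$ is bounded if and only if $\delta_I$ is bounded, and this happens if and only if $\lambda$ is bounded.
\end{theorem}

Our starting point is the work of Gonz\'alez and Landweber~\cite{GL}. They approach $\Emb(\P^m)$ through the height of a class on the space of unordered pairs of points of $\P^m$, pulled back from the dihedral group $D_8$. They also point out that the difference between the symmetric and the ordinary topological complexity, $\TC^S(\P^m)-\TC(\P^m)$, is not known to be bounded. As an application of Theorem~\ref{periodicity} we bound it on average.

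\begin{theorem}\label{TC}
Let $r\ge0$ and $J=\lfloor r/2\rfloor+1$. For $1\le a\le J$, the difference $\TC^S(\P^{N+r})-\TC(\P^{N+r})$ takes a single value $\Delta(r,a)$ on all $N$ with $\alpha(N)=a$ and $\nu(N)$ sufficiently large. Moreover
$$\Delta(r,1)+\cdots+\Delta(r,J)<6J.$$
\end{theorem}

\begin{remark}\label{limits}
Three things are not achieved here. We do not compute the thresholds in Theorem~\ref{periodicity}. We obtain no estimate for $q(r)$ or $F$, since these come from the Segal conjecture by a limit argument. And the boundedness of $\TC^S(\P^m)-\TC(\P^m)$ over all $m$ remains open.
\end{remark}

The method is to replace the cohomology class in~\cite{GL} by the stable cohomotopy Euler class, which is the complete obstruction. Obstructions in cohomology theories are traditionally evaluated by expanding a power of a sum $X+Y$, an idea going back to Hopf and Stiefel and used in \cite{Astey,BDM,Davis84,KW}. No such formula holds for the Euler class itself in stable cohomotopy. We show that one does hold for a high $2$-power of it, once the sphere spectrum is truncated at the relevant stem. This rests on James periodicity and on the congruence behind Teichm\"uller representatives, familiar in topology from Quillen's work~\cite{Quillen}. The complete obstruction then becomes a combination of fixed classes with binomial coefficients, and Theorem~\ref{periodicity} follows from the arithmetic of those coefficients. In the situation of Theorem~\ref{jumps} only two terms survive. Landweber's theorem gives their order, and the Segal conjecture shows that they do not cancel.

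\section{Preliminary facts on Euler classes}\label{prelim}

\begin{notation}
As in~\cite{GL,Handel}, the group $G=D_8$ acts freely on the Stiefel manifold $V_{m+1,2}$ of orthonormal $2$-frames in $\R^{m+1}$, by
$$\rho(u,v)=(v,u),\qquad\rho_1(u,v)=(-u,v),\qquad\rho_2(u,v)=(u,-v).$$
Let $G_0=\Z_2\times\Z_2$ be the subgroup generated by $\rho_1$ and $\rho_2$. The letter $\Gamma$ stands for $G$ or $G_0$. Let $W$ be the two-dimensional representation of $G$ given by the same formulas, and write $W|G_0=\xi_1\oplus\xi_2$. Let $L$ be the character of $G$ on which $\rho_1$ and $\rho_2$ act by $-1$ and $\rho$ acts trivially. Thus $L|G_0=\xi_1\otimes\xi_2$. The unit sphere of a representation $U$ is $S(U)$.
\end{notation}

For a virtual representation $U$, let $T_\Gamma(U)=(S^U)_{h\Gamma}$ be its Thom spectrum over $B\Gamma$. For a representation $U'$, the inclusion $S^0\to S^{U'}$ induces a map $T_\Gamma(U)\to T_\Gamma(U+U')$, called multiplication by the Euler class of $U'$. The Euler classes of $\xi_1$, $\xi_2$ and $L$ are denoted by $x$, $y$ and $e$. We write $i_*\colon T_{G_0}(U)\to T_G(U)$ for the projection and $i^!$ for the transfer in the opposite direction.

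A closed free $\Gamma$-manifold $\mathcal N$, with an equivariant stable isomorphism between its tangent bundle and $U$, has a fundamental class $[\mathcal N]\in\pi_0T_\Gamma(-U)$. Multiplying it by the Euler class of $U'$ gives the fundamental class of the zero set of any transverse equivariant map $\mathcal N\to U'$. For integers $A$, $B$ and $C\ge0$, put
$$\langle A,B,C\rangle=e^C\,[S(A\xi_1)\times S(B\xi_2)]\in\pi_0T_{G_0}(CL-A\xi_1-B\xi_2+2),$$
read as zero if $A\le0$ or $B\le0$. Then
\begin{equation}\label{shifts}
x\langle A,B,C\rangle=\langle A-1,B,C\rangle,\qquad y\langle A,B,C\rangle=\langle A,B-1,C\rangle .
\end{equation}

The manifold $V_{m+1,2}$ is a regular level set of the Gram map $(m+1)W\to\mathrm{Sym}^2W$, so its tangent bundle is stably $\tau_m=(m+1)W-\mathrm{Sym}^2W$. Define
$$\omega(m,M)=e^M[V_{m+1,2}]\in\pi_0T_G(ML-\tau_m),\qquad\theta(m,M)=i^!\omega(m,M).$$
Since $V_{m+1,2}$ is the zero set of the inner product $S((m+1)\xi_1)\times S((m+1)\xi_2)\to L$, we have
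\begin{equation}\label{theta}
\theta(m,M)=\langle m+1,m+1,M+1\rangle .
\end{equation}
The following criterion is standard.

\begin{proposition}\label{criterion}
Let $2M\ge3(m+1)$. Then $\P^m$ embeds in $\R^M$ if and only if $\omega(m,M)=0$, and immerses in $\R^M$ if and only if $\theta(m,M)=0$. Both classes have $2$-power order.
\end{proposition}

\begin{proof}
By Haefliger's theorem~\cite{Haefliger}, an embedding exists if and only if there is a map $g$, from the space of ordered pairs of distinct points of $\P^m$ to $S^{M-1}$, that changes sign when the points are switched. Such a $g$ gives the $G$-map $V_{m+1,2}\to S(ML)$ sending $(u,v)$ to $g([u+v],[u-v])$. Conversely, a $G$-map gives such a $g$: for unit vectors $u,v$ spanning distinct lines, evaluate it on the normalization of the orthogonal pair $(u+v,u-v)$.

By Haefliger and Hirsch~\cite{HH}, an immersion exists if and only if there is a map from the unit tangent bundle of $\P^m$ to $S^{M-1}$ that is odd in the tangent vector. This is the same as a $G_0$-map $V_{m+1,2}\to S(ML)$.

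In both cases we ask for a nowhere zero section of a bundle of rank $M$ over the $(2m-1)$-manifold $V_{m+1,2}/\Gamma$. Since $2m-1<2M-2$, one exists if and only if the stable cohomotopy Euler class vanishes~\cite[Part~II, \S4]{CJ}. By Atiyah duality that class lies in $\pi_0$ of $((V_{m+1,2})_+\wedge S^{ML-\tau_m})_{h\Gamma}$. This group maps isomorphically to $\pi_0T_\Gamma(ML-\tau_m)$, because $V_{m+1,2}$ is $(m-2)$-connected and $M>m$. The image of the Euler class is $\omega(m,M)$ or $\theta(m,M)$.

Finally, the Burnside ring element $t=[\Gamma/\ker L]$ factors through $S(L)_+\to S^0$, so
\begin{equation}\label{burnside}
e\,t=0 .
\end{equation}
As $t$ has underlying degree $2$, it acts invertibly on homotopy orbits once $2$ is inverted. This gives the last assertion.
\end{proof}

From now on spectra are localized at $2$. Let $\xi$ be the sign representation of $\Z_2$ and let $\P^\infty_{-k}=T_{\Z_2}(-k\xi)$. The free $\Z_2$-manifold $S(k\xi)$ has a fundamental class $[\P^{k-1}]\in\pi_{-1}(\P^\infty_{-k})$.

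\begin{theorem}[Landweber {\cite[Theorem~2.2]{Landweber}}; see also~\cite{GI}]\label{landweber}
For $k\ge1$, the degrees on fixed points of the $\Z_2$-equivariant stable maps $S^{k\xi}\to S^0$ are exactly the multiples of $2^{\mu(k)}$.\hfill$\square$
\end{theorem}

The isotropy separation sequence
$$\pi_0^{\Z_2}(S^{-k\xi})\longrightarrow\pi_0(S^0)\longrightarrow\pi_{-1}(\P^\infty_{-k})$$
is exact. Its first map is the degree on fixed points, and its second map takes $1$ to $\pm[\P^{k-1}]$. Hence:

\begin{corollary}\label{order}
The class $[\P^{k-1}]$ has order $2^{\mu(k)}$.\hfill$\square$
\end{corollary}

\section{Binomial expansions over the truncated sphere}\label{expansions}

In this section we present the results first and give the proofs afterwards.

\begin{notation}\label{constants}
Fix $q\ge1$, and put
$$f=2q+4,\qquad h=2^f,\qquad Q=2^{3q+3},\qquad K=11q+20 .$$
Note that $2^K=2^{4f+1}Q$. Let $R=\tau_{\le q}S$ be the Postnikov section of the sphere spectrum, a commutative ring spectrum. Let $I$ be the kernel of reduction to mod~$2$ cohomology in the commutative ring $R^{\mathrm{even}}(B\Gamma)$. Note that $2\in I$.
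\end{notation}

If $\dim U\ge-q$, then $\pi_0T_\Gamma(U)\to R_0T_\Gamma(U)$ is an isomorphism. This applies to the groups containing $\omega(m,2m-q)$ and $\theta(m,2m-q)$, where $\dim U=1-q$. So nothing is lost by computing in $R$-homology, on which $R^*(B\Gamma)$ acts by cap product.

\begin{lemma}[James periodicity]\label{orient}
For every representation $U$ of $\Gamma$, the bundle over $B\Gamma$ given by $QU$ is $R$-orientable.
\end{lemma}

Choose orientations of $QL$ and $QW$ over $BG$ and of $Q\xi_1$ over $BG_0$. Give $Q\xi_2$ the orientation conjugate under $\rho$ to that of $Q\xi_1$. Through these orientations $x^Q$, $y^Q$ and $e^Q$ become classes
$$X,Y\in R^Q(BG_0),\qquad E\in R^Q(BG),$$
with $Y=\rho^*X$. We use the orientations of $Q\xi_1$, $Q\xi_2$ and $QL$ to identify, up to a shift of degree, the groups $R_*T_{G_0}(U)$ for all $U$ whose multiplicities of $\xi_1$, $\xi_2$ and $L$ agree modulo $Q$. Over $G$ we use $QW$ and $QL$ in the same way. With these identifications, multiplication by $X$, $Y$ and $E$ is multiplication by $x^Q$, $y^Q$ and $e^Q$.

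\begin{lemma}\label{nilpotent}
We have $I^fe=0$ in the $L$-twisted $R$-cohomology of $B\Gamma$. In particular $2^fe=0$. If $\gamma,\gamma'\in R^{\mathrm{even}}(B\Gamma)$ are congruent modulo $I$, and $k>0$ is a multiple of $h$, then $\gamma^ke=\gamma'^ke$.
\end{lemma}

\begin{proposition}\label{binomial}
Let $k>0$ be a multiple of $h$, and let $\tr\colon R^*(BG_0)\to R^*(BG)$ be the transfer. Then
$$E^ke=\tr\big(X(X+Y)^{k-1}\big)\,e\ \mbox{ over }BG,\qquad E^ke=(X+Y)^ke\ \mbox{ over }BG_0 .$$
\end{proposition}

To apply this, write $m=Qa+b$ with $0\le b<Q$, and assume $a>h+1$. Then $M=2m-q$ satisfies the hypothesis of Proposition~\ref{criterion}. Define $s$ by $1\le s\le h$ and $s\equiv2a\bmod h$. For $u,v\ge0$ with $u+v=s$, set
\begin{equation}\label{z}
z_{u,v}=\langle\, b+1+Qu,\ b+1+Qv,\ Qs+2b-q+1\,\rangle .
\end{equation}
These classes depend only on $m$ modulo $Qh$. They are multiples of $e$, so they are killed by $2^f$. Finally, put
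$$\beta(a;u,v)=\binom{2a-u-v}{a-u}.$$

\begin{proposition}\label{formula}
With this notation,
$$\theta(m,2m-q)=\sum_{u+v=s}\beta(a;u,v)\,z_{u,v},$$
$$\omega(m,2m-q)=i_*\sum_{u+v=s}\beta(a;u+1,v)\,z_{u,v}.$$
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{orient}]
The space $BGL_1R$ has no homotopy above degree $q+1$, so $BO\to BGL_1R$ factors through $\tau_{\le q+1}BO$. The group of based homotopy classes of maps $B\Gamma\to\tau_{\le q+1}BO$ is filtered by subquotients of $H^j(B\Gamma;\pi_jBO)$ for $1\le j\le q+1$. Each of these is killed by $8$. So the group is killed by $8^{q+1}=Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{nilpotent}]
Let $D$ be the cofiber of $t\colon S^0\to S^0$, a spectrum with $\Gamma$-action. By~(\ref{burnside}), $e$ factors as $S^0\to D\to S^L$. The underlying spectrum of $D$ is the mod~$2$ Moore spectrum. Therefore the homotopy groups of $R\wedge D$ lie in degrees $0,\ldots,q+1$ and are killed by $4$.

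Refine the Postnikov tower of the $R$-module $R\wedge D$ by the subgroups $2\pi_j\subset\pi_j$. This gives an equivariant filtration with at most $2q+4=f$ quotients. Each quotient is a suspended Eilenberg--MacLane spectrum of an $\F[\Gamma]$-module, on which $R$ acts through $H\F$. So $I$ annihilates the cohomology of $B\Gamma$ with coefficients in each quotient, and $I^f$ annihilates the cohomology with coefficients in $R\wedge D$. This gives $I^fe=0$.

If $\gamma-\gamma'\in I^j$ with $j\ge1$, then
$$\gamma^2-\gamma'^2=(\gamma-\gamma')^2+2\gamma'(\gamma-\gamma')\in I^{j+1}.$$
Squaring $f$ times gives $\gamma^h\equiv\gamma'^h\bmod I^f$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{binomial}]
The transfer of the character $\xi_1$ takes the value $\xi_1(\rho_1\rho_2)=-1$ on $\rho_1$, and the value $\xi_1(\rho^2)=1$ on $\rho$. So $\tr(w_1(\xi_1))=w_1(L)$ in $H^1(BG;\F)$. The transfer commutes with Steenrod squares and $Q$ is a power of $2$, whence $\tr(w_1(\xi_1)^Q)=w_1(L)^Q$. In other words, $E\equiv\tr(X)\bmod I$. Lemma~\ref{nilpotent} gives $E^ke=\tr(X)^ke$.

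The restriction of $\tr(X)$ to $G_0$ is $X+Y$, which proves the second formula. The first one follows by Frobenius reciprocity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{formula}]
Put $k=2a-s$, a positive multiple of $h$, and put
$$M_0=2m-q-Qk=Qs+2b-q .$$
Then $M_0\ge1$, so $\omega(m,M_0)$ and $\theta(m,M_0)$ are multiples of $e$. Proposition~\ref{binomial} and the projection formula give
\begin{align*}
\theta(m,2m-q)&=E^k\theta(m,M_0)=(X+Y)^k\,\theta(m,M_0),\\
\omega(m,2m-q)&=E^k\omega(m,M_0)=i_*\big(X(X+Y)^{k-1}\,\theta(m,M_0)\big).
\end{align*}
By~(\ref{shifts}) and~(\ref{theta}), the class $X^jY^{k-j}\theta(m,M_0)$ vanishes if $j>a$ or $k-j>a$. Otherwise $j=a-u$ and $k-j=a-v$ with $u,v\ge0$ and $u+v=s$, and the class is $z_{u,v}$. Its coefficients in the two expansions are $\binom kj=\beta(a;u,v)$ and $\binom{k-1}{j-1}=\beta(a;u+1,v)$.
\end{proof}

\section{Binomial coefficients and Theorem~\ref{periodicity}}\label{arithmetic}

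Recall that $\nu\binom{2a}a=\alpha(a)$ and $\nu(j!)=j-\alpha(j)$.

\begin{lemma}\label{continuity}
Let $u,v\ge0$ and $1\le u+v\le h+1$. There is a function $g_{u,v}\colon\Z\to2^{-2f-1}\Z_{(2)}$ with the following properties.
\begin{enumerate}
\item $\beta(a;u,v)=\binom{2a}a\,g_{u,v}(a)$ for $a>h+1$.
\item If $a\equiv a'\bmod2^{4f+1}$, then $g_{u,v}(a)-g_{u,v}(a')\in2^f\Z_{(2)}$.
\item $g_{u,v}(0)=0$ if $uv>0$, and $g_{u,v}(0)=1/2$ if $uv=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may assume $u\ge v$. Put $w=u+v$ and $p=\lceil w/2\rceil$, so that $p\le u$. In terms of the falling factorials $(a)_j=a(a-1)\cdots(a-j+1)$,
$$\beta(a;u,v)=\binom{2a}a\frac{(a)_u(a)_v}{(2a)_w}.$$
Separating even and odd factors gives $(2a)_w=2^p(a)_p\,o(a)$, where $o$ is an integer polynomial taking only odd values. After cancelling $(a)_p$, the last fraction becomes
$$g_{u,v}(a)=\frac{(u-p)!\,v!}{2^p}\binom{a-p}{u-p}\binom av\frac1{o(a)},$$
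which is defined for all integers $a$. Since $(u-p)+v=\lfloor w/2\rfloor<2^f$, the constant factor has valuation
$$\lfloor w/2\rfloor-\alpha(u-p)-\alpha(v)-p\ \ge\ -2f-1 .$$
This gives the range of $g_{u,v}$, and part~1.

If $2^{4f+1}$ divides $d$ and $0<j<2^f$, then $2^{3f+1}$ divides $\binom dj=\frac dj\binom{d-1}{j-1}$. By Vandermonde's identity, replacing $a$ by $a+d$ does not change the two binomial coefficients in $g_{u,v}(a)$ modulo $2^{3f+1}$. Nor does it change $o(a)$ modulo $2^{3f+1}$. Part~2 follows.

For part~3, note that $\binom0v=0$ when $v>0$. When $v=0$, the rational function $g_{u,v}$ equals $\frac12\prod_{j=1}^{w-1}\frac{a-j}{2a-j}$, which is $\frac12$ at $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{periodicity}]
Write $m=Qa+b$ and $m'=Qa'+b$ with $0\le b<Q$. Then $a,a'>h+1$ and $a\equiv a'\bmod2^{4f+1}$. So $m$ and $m'$ give the same number $s$ and the same classes $z_{u,v}$. Set
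$$\kappa=\binom{2a'}{a'}\Big/\binom{2a}a .$$
Its valuation is $\alpha(m')-\alpha(m)\ge0$, so $\kappa\in\Z_{(2)}$. Lemma~\ref{continuity} gives
$$\beta(a';u,v)\equiv\kappa\,\beta(a;u,v)\bmod2^f\qquad(1\le u+v\le h+1).$$
Since $2^f$ kills each $z_{u,v}$, Proposition~\ref{formula} yields
\begin{align}
\theta(m',2m'-q)&=\kappa\,\theta(m,2m-q),\label{thetaratio}\\
\omega(m',2m'-q)&=\kappa\,\omega(m,2m-q).\label{omegaratio}
\end{align}

For~(\ref{omegaratio}) we must check that $i_*$ respects our identifications on the classes $z_{u,v}$. The orientation of $QW$ restricts to the product orientation of $Q\xi_1\oplus Q\xi_2$ times a unit $\epsilon\in R^0(BG_0)$, and $\epsilon\equiv1\bmod I$. So the identifications between the groups for $m$ and $m'$, made over $G$ and over $G_0$, differ by $\epsilon^{\pm(a'-a)}$. Since $h$ divides $a'-a$, Lemma~\ref{nilpotent} shows that this unit acts trivially on multiples of $e$.

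Parts~1 and~2 now follow from Proposition~\ref{criterion}. For part~3, Proposition~\ref{formula} shows that $\omega=\omega(m,2m-q)$ has the form $i_*z$. The composite $i_*i^!$ is multiplication by the Burnside ring element $[G/G_0]$, which restricts to $2$ on $G_0$. Therefore
$$i_*\theta(m,2m-q)=[G/G_0]\,i_*z=i_*(2z)=2\omega .$$
If $\P^m$ immerses in $\R^{2m-q}$, we get $2\omega=0$. If also $\alpha(m')>\alpha(m)$, then $\kappa$ is even, and~(\ref{omegaratio}) gives $\omega(m',2m'-q)=0$.

Lastly, suppose only that $\alpha(m)\ge9q+16$. Since $\alpha(b)\le3q+3$, we have $\alpha(a)\ge3f+1$, and in particular $a>h+1$. By Lemma~\ref{continuity}, every coefficient in Proposition~\ref{formula} is divisible by $2^f$. So $\omega(m,2m-q)=0$.
\end{proof}

\section{Case of $\P^{N+r}$ for $\alpha(N)>\mu(r+1)$}\label{large}

Both parts of Theorem~\ref{jumps} rest on the following special case of Proposition~\ref{formula}.

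\begin{lemma}\label{twoterms}
Let $m=N+r$, where $N>0$ is divisible by $2^K$ and $0\le r<Q$. Put $C=Qh+2r-q+1$. There is an integer $j$ with $\nu(j)=\alpha(N)-1$ such that
\begin{align*}
\theta(m,2m-q)&=j\,\langle r+1+Qh,\,r+1,\,C\rangle+j\,\langle r+1,\,r+1+Qh,\,C\rangle,\\
\omega(m,2m-q)&=j\;i_*\langle r+1+Qh,\,r+1,\,C\rangle .
\end{align*}
\end{lemma}

\begin{proof}
Here $b=r$, the number $a=N/Q$ is divisible by $2^{4f+1}$, and $s=h$. Take $j=\frac12\binom{2a}a$. By Lemma~\ref{continuity}, modulo $2^f$ the coefficient $\beta(a;u,v)$ is $0$ when $uv>0$ and is $j$ when $uv=0$. Thus only $z_{h,0}$ and $z_{0,h}$ contribute to $\theta$, and only $z_{h,0}$ contributes to $\omega$.
\end{proof}

\begin{proof}[Proof of part~1 of Theorem~\ref{jumps}]
If $r\ge Q$, then
$$\alpha(m)\ge\alpha(N)>\mu(r+1)\ge Q/2\ge9q+16,$$
and the last assertion of Theorem~\ref{periodicity} applies. So assume $r<Q$. We have
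$$T_{G_0}(2-A\xi_1-B\xi_2)=\Sigma\P^\infty_{-A}\wedge\Sigma\P^\infty_{-B},\qquad\langle A,B,0\rangle=[\P^{A-1}]\wedge[\P^{B-1}].$$
By Corollary~\ref{order}, $2^{\mu(r+1)}$ therefore kills $\langle r+1+Qh,r+1,C\rangle$. The integer $j$ in Lemma~\ref{twoterms} has valuation $\alpha(N)-1\ge\mu(r+1)$. Hence $\omega(m,2m-q)=0$.
\end{proof}

\section{Case of $\P^{N+r}$ for $\alpha(N)\le\mu(r+1)$}\label{small}

Now $j[\P^r]\ne0$, and we must show that this remains visible in $\theta(m,2m-q)$ when $q$ is large. We use the Segal conjecture in the following form \cite{AGM,Carlsson}: for a finite $2$-group and a finite genuine equivariant spectrum, the map from fixed points to homotopy fixed points is a $2$-adic equivalence.

The next lemma is Lin's theorem~\cite{Lin} with coefficients in a stunted projective spectrum. Closely related splittings appear in~\cite{MSZ}. We include a proof of the form we need.

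\begin{lemma}\label{segal}
Let $A\ge1$ and let $\gamma\in\pi_{-1}(\P^\infty_{-A})$ be nonzero. Then $\gamma\wedge[\P^{k-1}]$ is nonzero in $\pi_{-2}(\P^\infty_{-A}\wedge\P^\infty_{-k})$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
Write $G_0=H\times H'$, where $H=\ker\xi_1$ and $H'=\ker(L|G_0)$. Regard $\mathcal P=\P^\infty_{-A}$ as $T_{H'}(-A\xi_1)$, and let $H$ act trivially on it. Its Tate spectrum is
$$\mathcal P^{tH}\simeq\operatorname*{holim}_k\ \Sigma\,\mathcal P\wedge\P^\infty_{-k},$$
and the canonical map $\mathcal P\to\mathcal P^{tH}$ has components $\pm1\wedge[\P^{k-1}]$; see \cite[\S16]{GM}. For odd $k$ the terms of the limit have finite homotopy groups, so there is no $\lim^1$ term. As $\mathcal P$ has finite type, it suffices to find a left inverse to $\mathcal P\to\mathcal P^{tH}$ after $2$-completion.

We work with genuine $G_0$-spectra. Let $\mathcal F$ be the family of subgroups that do not contain $H'$, and let $Z=E\mathcal F_+\wedge S^{-A\xi_1}$. There is a cofiber sequence of genuine $H$-spectra
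$$Z^{H'}\longrightarrow(S^{-A\xi_1})^{H'}\longrightarrow\Phi^{H'}S^{-A\xi_1}=S^0 .$$
Fixed points and homotopy fixed points under $H$ agree $2$-adically for the middle term, by the Segal conjecture for $G_0$ and for $H'$. They agree for the last term by the Segal conjecture for $H$. So they agree for $Z^{H'}$.

Inflate the $H'$-spectrum $EH'_+\wedge S^{-A\xi_1}$ along $G_0\to G_0/H\cong H'$. The result maps to $Z$ by a map which is an equivalence of $H'$-spectra. Together with the Adams isomorphism $\mathcal P\simeq(EH'_+\wedge S^{-A\xi_1})^{H'}$, this gives an $H$-map from the inflation of $\mathcal P$ to $Z^{H'}$ which is a nonequivariant equivalence. Consequently $\mathcal P^{tH}$ is the $2$-completion of $\Phi^H(Z^{H'})=(Z\wedge S^{\infty L})^{G_0}$, and the canonical map is induced by
\begin{equation}\label{composite}
\mathcal P\longrightarrow Z^{G_0}\longrightarrow(Z\wedge S^{\infty L})^{G_0}.
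\end{equation}

Now $(S^{\infty L})^H=S^0$, and $(E\mathcal F)^H$ is a contractible free $H'$-space. So passing to geometric $H$-fixed points gives a map
$$(Z\wedge S^{\infty L})^{G_0}\longrightarrow(\Phi^HZ)^{H'}=(EH'_+\wedge S^{-A\xi_1})^{H'}\simeq\mathcal P .$$
Since $\Phi^H$ undoes inflation, this is left inverse to~(\ref{composite}).
\end{proof}

For $k\ge1$ consider
$$\eta_k=[S((r+1)\xi_1)\times S(kL)]\in\pi_0T_{G_0}(2-(r+1)\xi_1-kL).$$
Under the decomposition $G_0=H\times H'$ this is the class $[\P^r]\wedge[\P^{k-1}]$. The next lemma links it to our obstruction.

\begin{lemma}\label{exchange}
Let $k\ge1$ and $q=k+2r+1$. Under the identifications of Section~\ref{expansions},
$$\langle r+1,\,Qh,\,Qh-k\rangle=\eta_k .$$
\end{lemma}

\begin{proof}
The group $G_0$ acts freely on $S((r+1)\xi_1)\times S(Qh\,\xi_2\oplus(k+1)L)$. Let $\zeta$ be the fundamental class. Taking zero sets of coordinate functions gives
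$$E^he\,\zeta=e^{Qh-k}\cdot e^{k+1}\zeta=\langle r+1,Qh,Qh-k\rangle,\qquad Y^he\,\zeta=\eta_k .$$
It also gives $X\zeta=0$, because $Q\ge r+1$. By Proposition~\ref{binomial},
$$E^he\,\zeta=(X+Y)^he\,\zeta=Y^he\,\zeta.\qedhere$$
\end{proof}

\begin{proof}[Proof of part~2 of Theorem~\ref{jumps}]
We first treat $N$ with $\nu(N)$ large. By Corollary~\ref{order} and Lemma~\ref{segal}, there is $k\ge1$, depending only on $r$, such that
$$2^{\mu(r+1)-1}\eta_k\ne0 .$$
Take $q=k+2r+1$. The spectrum carrying $\eta_k$ has its bottom cell in dimension $1-r-k\ge-q$, so the class above is also nonzero in $R$-homology.

Suppose that $2^K$ divides $N$, and that $\alpha(N)\le\mu(r+1)$. In Lemma~\ref{twoterms} we then have $C=Qh-k$ and $\nu(j)\le\mu(r+1)-1$. Multiplication by $y^{r+1}$ kills the first of the two terms of $\theta$, by~(\ref{shifts}). With Lemma~\ref{exchange} we obtain
$$y^{r+1}\,\theta(m,2m-q)=j\,\langle r+1,Qh,Qh-k\rangle=j\,\eta_k\ne0 .$$
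So $\P^m$ does not immerse in $\R^{2m-q}$.

It remains to remove the condition on $\nu(N)$. Suppose that $\alpha(N_n)\le\mu(r+1)$ for a sequence $N_n$ with $\delta_I(N_n+r)\to\infty$. Then $N_n\to\infty$. Passing to a subsequence, we may assume that $N_n$ converges $2$-adically. The limit has finitely many nonzero digits, so it is an integer $c\ge0$. Put $N_n'=N_n-c$. Then $\nu(N_n')\to\infty$ and, for large $n$, we have $N_n'>0$ and
$$\alpha(N_n')\le\alpha(N_n)\le\mu(r+c+1).$$
The case already proved, with $r+c$ in place of $r$, shows that the numbers $\delta_I(N_n'+r+c)=\delta_I(N_n+r)$ are bounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Let $r=\lambda(m)$. If $r<m$, part~2 of Theorem~\ref{jumps} with $N=m-r$ gives $\delta_I(m)<q(r)$. If $r=m$, then $\delta_I(m)\le r$. So we may take $F(r)=\max\{q(r),r\}$.

For the lower bound, suppose that $q\ge1$ and that $\P^m$ does not embed in $\R^{2m-q}$. We claim that $\lambda(m)\le d$, where
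$$d=2(9q+16+K)=40q+72 .$$
Write $m=N+r$, with $0\le r<2^K$ and $N$ divisible by $2^K$. By Theorem~\ref{periodicity}, $\alpha(N)\le\alpha(m)<9q+16$. If $r\ge d$, then
$$\alpha(m-d)\le\alpha(N)+K\le d/2\le\mu(d+1),$$
so $\lambda(m)\le d$. If $r<d$, then either $N=0$ or part~1 of Theorem~\ref{jumps} forces $\alpha(N)\le\mu(r+1)$. In both cases $\lambda(m)\le r<d$. This proves the claim.

Applying the claim with $q=\delta_E(m)+1$ gives $\lambda(m)\le40\,\delta_E(m)+112$.
\end{proof}

\section{The symmetric topological complexity of $\P^m$}\label{robots}

We use the reduced normalization of~\cite{GL} for both invariants. For $m\ge16$,
$$\TC(\P^m)=\Imm(\P^m),\qquad\TC^S(\P^m)=\Emb(\P^m).$$
The first equality is due to Farber, Tabachnikov and Yuzvinsky~\cite{FTY}, and the second to Gonz\'alez and Landweber~\cite{symmotion} (see also~\cite[\S1]{GL}). So Theorems~\ref{periodicity}, \ref{jumps} and~\ref{bounded} are also statements about motion planning in $\P^m$, and
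$$\TC^S(\P^m)-\TC(\P^m)=\delta_I(m)-\delta_E(m).$$

\begin{proof}[Proof of Theorem~\ref{TC}]
Let $N$ be even with $1\le\alpha(N)\le J$. Then $2\alpha(N)-2\le r\le2J-1$, and~(\ref{davis}) gives
\begin{equation}\label{sixJ}
\delta_I(N+r)\le2r+2\alpha(N)-1\le6J-3 .
\end{equation}
Now let $\nu(N)\ge66J+20$. Then parts~1 and~2 of Theorem~\ref{periodicity} apply for every $q\le6J$. They show that $\delta_I(N+r)$ and $\delta_E(N+r)$ depend only on $a=\alpha(N)$. Call these values $d_I(a)$ and $d_E(a)$, so that $\Delta(r,a)=d_I(a)-d_E(a)$.

Part~3 of the same theorem says that the two sequences interlace:
$$0\le d_E(1)\le d_I(1)\le d_E(2)\le d_I(2)\le\cdots\le d_E(J)\le d_I(J).$$
Hence $\Delta(r,1)+\cdots+\Delta(r,J)\le d_I(J)$, which is less than $6J$ by~(\ref{sixJ}).
\end{proof}

\end{document}
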